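\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{SA}[theorem]{Standing Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Pm}{\mathcal{P}^-}
\newcommand{\Pp}{\mathcal{P}^+}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\uF}{\underline{F}}
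\newcommand{\oF}{\overline{F}}
\newcommand{\uU}{\underline{U}}
\newcommand{\oU}{\overline{U}}
\newcommand{\uu}{\underline{u}}
\newcommand{\ou}{\overline{u}}
\newcommand{\oD}{\overline{D}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Wl}{W^{2,d}_{\mathrm{loc}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[Homogenization with measurable coefficients]{Stochastic Homogenization of Fully Nonlinear Elliptic Equations with Measurable Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly elliptic equations $F(D^2u,x/\ep,\omega)=f$ in stationary ergodic media, with no convexity assumption and no regularity in the space variable. The comparison principle, on which the existing homogenization theory rests, fails in this class. We prove that the set of all solutions homogenizes. There are two deterministic uniformly elliptic operators $\uF\le\oF$ such that, almost surely, the $L^d$-viscosity solutions of the Dirichlet problem converge in the Hausdorff distance to the set of solutions of $\uF(D^2u)\le f\le\oF(D^2u)$. The minimal and maximal solutions converge to the solutions of the two effective equations, at an algebraic rate under a finite range of dependence. In a periodic medium, the two operators agree for all periodic source terms if and only if the underlying Dirichlet problems are uniquely solvable. For linear equations we obtain a quenched invariance principle without weak uniqueness: the set of all solutions of the martingale problem converges to the set of laws of a $G$-Brownian motion. The proof applies the ergodic theorem to stationary contact sets built from minimal solutions.
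\end{abstract}

\maketitle

\section{Introduction}

The basic theorem of stochastic homogenization says that a uniformly elliptic equation with rapidly oscillating, stationary and ergodic coefficients behaves on large scales like one deterministic equation. In non-divergence form it is due to Papanicolaou and Varadhan \cite{PV} and Yurinski\u{\i} \cite{Y} for linear equations, and to Caffarelli, Souganidis and Wang \cite{CSW} for fully nonlinear ones. In divergence form, bounded measurable coefficients suffice \cite{JKO}. In non-divergence form, the theorem is known only under conditions that make the oscillating problem uniquely solvable. For general nonlinear operators, the standard condition is H\"older continuity in space with an exponent larger than $1/2$. Armstrong and Smart \cite{AS1,AS2} point out that its purpose is to secure the comparison principle, and the estimates in \cite{AS2} do not depend on it. For measurable coefficients, however, comparison is false in every dimension $d\ge3$, see \cite{N,Saf}. To our knowledge, the following question has therefore remained open:
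\begin{enumerate}[label=(\roman*),series=q]
\item How do solutions behave on large scales if the medium is only measurable?
\end{enumerate}
Two further questions come with it:
\begin{enumerate}[resume*=q]
\item Is uniqueness at the microscopic scale necessary for a single effective equation?
\item What replaces the quenched invariance principle for a balanced diffusion whose martingale problem is not well posed?
\end{enumerate}

Measurable coefficients are the natural class here. They are all that the Krylov--Safonov theory needs, and they arise from any medium with phases and from any feedback control. We show that (i) the whole solution set converges, and its limit is described by \emph{two} effective operators (Theorem~\ref{thm:main}), (ii) in periodic media, uniqueness is necessary and sufficient once source terms are allowed (Theorem~\ref{thm:criterion}), and (iii) the scaling limit is a $G$-Brownian motion (Theorem~\ref{thm:GBM}).

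\subsection{Setting and the role of comparison}
We study the Dirichlet problem
\begin{equation}\label{eq:DP}
\begin{cases} F(D^2u,x/\ep,\omega)=f(x), & x\in D,\\ u(x)=g(x), & x\in\partial D,\end{cases}
\end{equation}
where $F$ is uniformly elliptic, measurable in $x$, stationary and ergodic, and $f,g$ are continuous. Solutions are $L^d$-viscosity solutions in the sense of \cite{CCKS}. They form a set $\cS^\ep$ with a least element $\uu^\ep$ and a greatest element $\ou^\ep$, see \cite{JS}.

The obstacle method of \cite{CSW} identifies one threshold from supersolutions and one from subsolutions. Comparison is what makes the two agree, see \cite[Section~3]{AS1}. Without it, the problem cannot be reduced to the regular case by smoothing $F$, because different smoothings may select different solutions at each fixed $\ep$.

\subsection{Main results}
Theorem~\ref{thm:main} provides deterministic uniformly elliptic operators $\uF\le\oF$ such that, almost surely,
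\[
\cS^\ep\ \longrightarrow\ \big\{u\in C(\oD)\colon \uF(D^2u)\le f\le\oF(D^2u)\text{ in }D,\ u=g\text{ on }\partial D\big\}
\]
in the Hausdorff distance. Thus every limit of solutions satisfies the two inequalities, and every function that satisfies them is a limit of exact solutions. Moreover, $\uu^\ep$ and $\ou^\ep$ converge to the solutions of $\uF(D^2u)=f$ and $\oF(D^2u)=f$. Under a finite range of dependence, they do so at the algebraic rate known for H\"older continuous media (Proposition~\ref{prop:rate}).

If the microscopic problem is uniquely solvable, for whatever reason, then $\uF=\oF$ and the classical conclusion follows. This covers every measurable medium in the plane (Proposition~\ref{prop:equal}). Conversely, any failure of uniqueness in a periodic medium survives homogenization after a suitable continuous source term is added (Theorem~\ref{thm:criterion}).

For a linear equation, $\uF$ and $\oF$ are the concave and convex Bellman operators of a compact convex set $\cA$ of matrices, which need not be a singleton if $d\ge3$ (Proposition~\ref{prop:linear}). Theorem~\ref{thm:GBM} states that the rescaled weak solutions of the associated stochastic equation converge, as a set, to the martingales whose covariance takes values in $2\cA$. Non-uniqueness in law at small scales thus becomes volatility uncertainty at large scales.

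\subsection{Strategy of the proof}
A minimal solution can be compared with every supersolution on every subdomain, because it is a uniform limit of Sobolev subsolutions (Lemma~\ref{lem:extremal}). We use no other comparison for $F$. Following \cite{CSW}, we locate the effective operator by the density of a contact set. Our contact set consists of the points at which the minimal solutions with zero boundary values are non-positive in \emph{all} balls. It is stationary, so the ordinary ergodic theorem applies. If its density is positive, minimal solutions are asymptotically non-positive. If its density is zero, then a supersolution can have interior minima only on a set of small measure, and the Aleksandrov--Bakelman--Pucci (ABP) estimate shows that minimal solutions are asymptotically non-negative (Proposition~\ref{prop:quadratic}). The perturbed test function method \cite{E} then gives the convergence of $\uu^\ep$, and reflection gives that of $\ou^\ep$.

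To realize a given limit, we approximate it from both sides by solutions of penalized effective equations. We lift these to a subsolution and a supersolution at scale $\ep$ and place an exact solution between them.

\subsection{Related literature}
Periodic homogenization of fully nonlinear equations goes back to \cite{E}. The obstacle method was simplified in \cite{AS1} and quantified in \cite{CS}, and algebraic rates were obtained in \cite{AS2}. Uniform ellipticity has been relaxed in \cite{AS3,HM}, in settings where the microscopic problem remains well posed. For discontinuous coefficients, homogenization and $G$-convergence of linear equations have been studied under Cordes-type conditions, which give $W^{2,2}$-solvability, see \cite{ZS,Spr} and also \cite{K85}.

The tools in Section~\ref{sec:extremal} are largely known, and we prove them in the form that we need. Extremal solutions were constructed by Jensen and \'Swi\k{e}ch \cite{JS}, their approximation by cutoff equations is due to Krylov \cite{K12,K18}, and Lemma~\ref{lem:between} is a version of Perron's method, see \cite{Ko}. Lemma~\ref{lem:regular} adapts the penalized Pucci equation of Criens, Park and Park \cite[Lemma~4.2]{CPP}. Their stochastic representation of minimal solutions is used in the proof of Theorem~\ref{thm:GBM}. For $G$-Brownian motion and its description by martingale laws, see \cite{P,DNS}.

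\subsection{Organization}
Section~\ref{sec:setting} contains the assumptions and the results that we quote. Section~\ref{sec:results} states the homogenization theorem and its consequences, and Section~\ref{sec:proof} proves it. Theorems~\ref{thm:criterion} and~\ref{thm:GBM} are proved in Appendices~\ref{app:criterion} and~\ref{app:GBM}.

\section{The Random Setting}\label{sec:setting}

Fix $d\ge2$ and $0<\lambda\le\Lambda$. A \emph{domain} is a bounded Lipschitz domain in $\R^d$, balls are open, and $|E|$ is the Lebesgue measure of $E$. On the space $\Sd$ of symmetric matrices, define
\[
\Pm(M):=\min_{\lambda I\le A\le\Lambda I}\tr(AM),\qquad \Pp(M):=\max_{\lambda I\le A\le\Lambda I}\tr(AM).
\]
Let $\cE$ be the class of Borel functions $G\colon\Sd\times\R^d\to\R$ with $\|G\|:=\sup_x|G(0,x)|<\infty$ and
\[
\Pm(M-N)\le G(M,x)-G(N,x)\le\Pp(M-N),\qquad M,N\in\Sd,\ x\in\R^d.
\]
The reflection $G^*(M,x):=-G(-M,x)$ maps $\cE$ to itself.

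\begin{SA}\label{SA}
The group $\mathbb{G}$, which is $\Z^d$ or $\R^d$, acts measurably and ergodically on a probability space $(\Omega,\mathcal F,\bP)$ by measure preserving maps $(T_z)_{z\in\mathbb G}$. The function $F\colon\Sd\times\R^d\times\Omega\to\R$ is jointly measurable, and there is a constant $K$ such that, for all $\omega\in\Omega$ and $z\in\mathbb G$,
\[
F(\cdot,\cdot,\omega)\in\cE,\qquad \|F(\cdot,\cdot,\omega)\|\le K,\qquad F(\cdot,\cdot+z,\omega)=F(\cdot,\cdot,T_z\omega).
\]
\end{SA}

We write $F^\ep(M,x):=F(M,x/\ep,\omega)$ and usually suppress $\omega$.

\begin{example}
The assumption covers Isaacs operators $\inf_\alpha\sup_\beta\{\tr(a^{\alpha\beta}(x,\omega)M)+r^{\alpha\beta}(x,\omega)\}$ with countable control sets, $\lambda I\le a^{\alpha\beta}\le\Lambda I$ and uniformly bounded $r^{\alpha\beta}$, for arbitrary stationary measurable coefficients. Random checkerboards are a special case. A $\Z^d$-periodic operator in $\cE$ corresponds to a one-point space $\Omega$.
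\end{example}

\begin{definition}[\cite{CCKS}]\label{def:visc}
Let $G\in\cE$, let $V$ be open and $h\in L^\infty(V)$. A function $u\in C(V)$ is a \emph{supersolution} of $G=h$, written $G(D^2u,x)\le h$, if
\[
\lim_{r\searrow0}\ \essinf_{x\in B_r(x_0)}\big(G(D^2\varphi(x),x)-h(x)\big)\le0
\]
whenever $\varphi\in\Wl(V)$ and $u-\varphi$ has a local minimum at $x_0\in V$. It is a \emph{subsolution}, written $G(D^2u,x)\ge h$, if $-u$ is a supersolution of $G^*=-h$. A \emph{solution} is both.
\end{definition}

It is immediate that the minimum of two supersolutions is a supersolution. Moreover, if $G(D^2u,x)\le h$ and $\varphi\in\Wl$, then
\begin{equation}\label{eq:add}
\begin{aligned}
\Pp(D^2\varphi)\le h'\text{ a.e.}\ &\Longrightarrow\ G(D^2(u+\varphi),x)\le h+h',\\
G(D^2\varphi,x)\ge h'\text{ a.e.}\ &\Longrightarrow\ \Pm(D^2(u-\varphi))\le h-h'.
\end{aligned}
\end{equation}
We use the following standard results and their reflections.
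\begin{enumerate}[label=(V\arabic*)]
\item \emph{Consistency.} A function in $\Wl$ is a supersolution if and only if it satisfies the inequality almost everywhere. For continuous $G$ and $h$, it suffices to test with $C^2$-functions \cite[Lemma~2.5, Proposition~2.9, Corollary~3.7]{CCKS}.
\item \emph{ABP estimate.} If $V$ is bounded, $u\in C(\overline V)$ and $\Pm(D^2u)\le h$ in $V$, then $u\ge\min_{\partial V}u-C\diam(V)\|h^+\|_{L^d(V)}$, with $C=C(d,\lambda,\Lambda)$ \cite[Proposition~3.3]{CCKS}.
\item \emph{Existence.} For every domain $D$, $g\in C(\partial D)$ and $h\in L^\infty(D)$, the set $\cS(G,D,g,h)$ of solutions $u\in C(\oD)$ of $G=h$ with $u=g$ on $\partial D$ is non-empty \cite[Theorem~4.1]{CKLS}. For $G=\mathcal P^\pm$, the solution is unique and bounded in $\Wl(D)$ in terms of $\|g\|_\infty+\|h\|_{L^d}$ \cite[Lemma~3.1, Corollary~3.10]{CCKS}.
\item \emph{Compactness.} Consider functions with $\Pm(D^2u)\le L$ and $\Pp(D^2u)\ge-L$ in $D$, for a fixed $L$. Any uniformly bounded family of them is locally equicontinuous, and those with fixed continuous boundary values form a relatively compact subset of $C(\oD)$, see \cite[Chapter~4]{CC} and use the barriers from (V3).
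\item \emph{Stability.} Let $\|G_n\|+\|h_n\|_\infty$ be bounded, and let $G_n(M,\cdot)-h_n\to G(M,\cdot)-h$ locally in measure for every $M$. Then locally uniform limits of supersolutions of $G_n=h_n$ are supersolutions of $G=h$ \cite[Theorem~3.8]{CCKS}.
\end{enumerate}
The set $\cS(G,D,g,h)$ has a least element $\uU(G,D,g,h)$, see \cite{JS} or Lemma~\ref{lem:extremal}. Its greatest element is $\oU(G,D,g,h):=-\uU(G^*,D,-g,-h)$. If $G$ does not depend on $x$ and $h\in C(\oD)$, the two coincide \cite{IL}.

\section{A Homogenization Theorem for the Set of Solutions}\label{sec:results}

\subsection{Main results}
Given a domain $D$, $f\in C(\oD)$ and $g\in C(\partial D)$, let $\cS^\ep:=\cS(F^\ep,D,g,f)$, and let $\uu^\ep$ and $\ou^\ep$ be its least and greatest elements.

\begin{theorem}\label{thm:main}
Under Standing Assumption~\ref{SA}, there are operators $\uF\le\oF$ in $\cE$, independent of $x$ and $\omega$, and an event $\Omega_0$ of probability one such that the following holds for all $\omega\in\Omega_0$ and all $D,f,g$, as $\ep\to0$.
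\begin{enumerate}[label=\textup{(\alph*)}]
\item The functions $\uu^\ep$ and $\ou^\ep$ converge uniformly on $\oD$ to the solutions $\uu$ and $\ou$ of $\uF(D^2\uu)=f$ and $\oF(D^2\ou)=f$ with boundary values $g$.
\item The sets $\cS^\ep$ converge, in the Hausdorff distance of $C(\oD)$, to
\[
\cS:=\big\{u\in C(\oD)\colon \uF(D^2u)\le f\text{ and }\oF(D^2u)\ge f\text{ in }D,\ u=g\text{ on }\partial D\big\}.
\]
\end{enumerate}
\end{theorem}

The proof occupies Section~\ref{sec:proof}.

\begin{remark}
If $H\in\cE$ satisfies $\uF(M)\le H(M,x)\le\oF(M)$, then every solution of $H(D^2u,x)=f$ with boundary values $g$ lies in $\cS$. So each such equation, including those with spatially varying $H$, is a homogenized limit of \eqref{eq:DP} along a suitable choice of solutions.
\end{remark}

We say that $F$ has \emph{unit range of dependence} if the families $(F(M,x,\cdot))_{M,\,x\in V}$ and $(F(M,x,\cdot))_{M,\,x\in V'}$ are independent whenever $V$ and $V'$ have distance at least one.

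\begin{proposition}\label{prop:rate}
Let $F$ have unit range of dependence, let $D$ be smooth, $f$ and $g$ Lipschitz, and $0<p<d$. There are $\alpha=\alpha(d,\lambda,\Lambda,p)>0$ and $C<\infty$ such that
\[
\bP\big(\|\uu^\ep-\uu\|_\infty+\|\ou^\ep-\ou\|_\infty>C\ep^\alpha\big)\le C\exp(-\ep^{-p}),\qquad 0<\ep\le1.
\]
\end{proposition}

\begin{proof}
By \cite[Theorem~1.2]{AS2}, this estimate holds if in addition $|F(M,x)-F(M,y)|\le L(1+|M|)|x-y|$, with $C$ depending only on $d,\lambda,\Lambda,K,p,D$ and the Lipschitz norms of $f,g$, and not on $L$. For $k\ge K$, let $F_k:=\min\{F,\Pm+k\}$, and let $F_{k,\eta}$ be its mollification in $x$ at scale $\eta\le1/2$. This operator satisfies the additional condition. Its range of dependence is at most two, since by Fubini's theorem an average of $F_k(M,\cdot)$ over a set is almost surely determined by the values on that set. Let $u^\ep_{k,\eta}$ be the corresponding solution and $u_{k,\eta}$ its homogenized limit. After a dilation and a slight increase of $p$, the cited theorem gives
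\[
\bP\big(\|u^\ep_{k,\eta}-u_{k,\eta}\|_\infty>C\ep^\alpha\big)\le C\exp(-\ep^{-p}),
\]
uniformly in $k$ and $\eta$. By (V4), (V5) and Lemma~\ref{lem:extremal}, we have $\lim_k\lim_{\eta\to0}u^\ep_{k,\eta}=\uu^\ep$ for all $\ep$ and $\omega$. By (V4), the deterministic functions $u_{k,\eta}$ have an iterated limit $u_*$ along subsequences. Fatou's lemma transfers the estimate to $\uu^\ep-u_*$, and Theorem~\ref{thm:main} shows that $u_*=\uu$. For $\ou^\ep$, apply the same argument to $F^*$.
\end{proof}

\subsection{Equality of the effective operators}

\begin{proposition}\label{prop:equal}
Suppose that, almost surely, $\cS(F,B,q,c)$ is a singleton for all balls $B$, quadratic polynomials $q$ and constants $c$. Then $\uF=\oF$, and all solutions of \eqref{eq:DP} converge to the same limit. The hypothesis always holds if $d=2$.
\end{proposition}

\begin{proof}
By scaling, $\uU(F^\ep,B,q,c)=\oU(F^\ep,B,q,c)$. For $c=\uF(D^2q)$ the common limit is $q$, and hence $\oF(D^2q)=c$.

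For $d=2$ we recall the classical contraction argument, see \cite{MPS}. Let $M^\circ$ be the trace-free part of $M$, and use the Hilbert--Schmidt norm. By ellipticity, the equation $F(M,x)=c$ can be written as $\tr M=H(M^\circ,x)$, with $H(0,\cdot)$ bounded. The difference of two matrices solving it at the same $x$ has eigenvalues $\mu_1\ge0\ge\mu_2$ with $|\mu_1+\mu_2|\le\kappa(\mu_1-\mu_2)$, where $\kappa=(\Lambda-\lambda)/(\Lambda+\lambda)<1$. Hence $H(\cdot,x)$ is $\sqrt2\kappa$-Lipschitz. For $v\in W^{2,2}(B)\cap W^{1,2}_0(B)$, the Miranda--Talenti inequality $\|D^2v\|_2\le\|\Delta v\|_2$ gives $\sqrt2\|(D^2v)^\circ\|_2\le\|\Delta v\|_2$. Banach's fixed point theorem therefore yields a solution in $q+W^{2,2}(B)\cap W^{1,2}_0(B)$. It is the only solution, by \eqref{eq:add} and (V2).
\end{proof}

The next result is a converse. Its proof is in Appendix~\ref{app:criterion}.

\begin{theorem}\label{thm:criterion}
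For a $\Z^d$-periodic operator $F\in\cE$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every continuous periodic $\sigma$, the two effective operators of $F-\sigma$ coincide.
\item For every continuous periodic $\sigma$, every domain $D$ and every $g\in C(\partial D)$, the set $\cS(F,D,g,\sigma)$ is a singleton.
\end{enumerate}
If \textup{(ii)} fails, then $\sigma$ can be chosen such that $G:=F-\sigma$ satisfies $\underline G(0)<\overline G(0)$.
\end{theorem}

Since $F-\sigma$ is continuous whenever $F$ is, classical homogenization of continuous periodic operators is the same problem as uniqueness for them. We do not address the latter problem here.

\subsection{Linear equations and diffusions}
Now let $F(M,x,\omega)=\tr(a(x,\omega)M)$, where $a$ is symmetric and $\lambda I\le a\le\Lambda I$.

\begin{proposition}\label{prop:linear}
There is a compact convex set $\cA\subset\{\lambda I\le A\le\Lambda I\}$ such that
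\[
\uF(M)=\min_{A\in\cA}\tr(AM),\qquad \oF(M)=\max_{A\in\cA}\tr(AM).
\]
For every $d\ge3$, there is a periodic uniformly elliptic $a$ for which $\cA$ is not a singleton.
\end{proposition}

\begin{proof}
The map $(g,h)\mapsto\uU(F^\ep,B_1,g,h)$ is positively homogeneous. It is also superadditive. Indeed, by Lemma~\ref{lem:extremal}, minimal solutions are limits of Sobolev subsolutions, and the sum of two such subsolutions lies below every solution for the summed data. Let $q_1,q_2$ be quadratic polynomials and $c_i:=\uF(D^2q_i)$. Letting $\ep\to0$, we find that $q_1+q_2$ lies below the solution of $\uF(D^2u)=c_1+c_2$ with the same boundary values. So $q_1+q_2$ is not a strict supersolution, that is, $\uF(D^2q_1+D^2q_2)\ge c_1+c_2$. Thus $\uF$ is concave and positively homogeneous, and $\uF\ge\Pm$. This gives the first formula. The second follows from $F^*=F$.

For $d\ge3$, Nadirashvili \cite{N} constructed a uniformly elliptic measurable $a$ on a ball, together with two sequences of smooth, uniformly elliptic approximations converging almost everywhere, whose solutions for the same boundary values have different limits. By (V5), both limits are solutions. Rescale the ball to radius $1/4$ and extend $a$ periodically. Let $\sigma$ and $G$ be as in the last assertion of Theorem~\ref{thm:criterion}, and put $c:=\overline G(0)$. By the first paragraph,
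\[
N_\ep(h):=\big\|\oU(F^\ep,B_1,0,h(\cdot/\ep))-\uU(F^\ep,B_1,0,h(\cdot/\ep))\big\|_\infty
\]
is a seminorm in $h$. Theorem~\ref{thm:main}, applied to $G$, shows that $N_\ep(\sigma+c)$ has a positive limit. Choose a constant $L$ with $\theta:=\sigma+c+L\ge1$. Then $N_\ep(1)$ and $N_\ep(\theta)$ cannot both tend to zero. Since $N_\ep(\theta)$ is the quantity $N_\ep(1)$ for the coefficient $a/\theta$, one of the coefficients $a$ and $a/\theta$ has two different effective operators.
\end{proof}

Let $X$ be the coordinate process on $C(\R_+;\R^d)$, and let $\rho$ be the bounded Lipschitz metric on the laws on this space. Let $\cK^\ep(x)$ be the set of laws under which $X$ is a martingale with
\[
X_0=x,\qquad \langle X\rangle_t=2\int_0^ta(X_s/\ep,\omega)\,ds.
\]
These are the solutions of the rescaled martingale problem. Let $\cK$ be the set of laws under which $X$ is a martingale with $X_0=0$ whose covariation $\langle X\rangle$ has a density with values in $2\cA$. This is the family of laws of the $G$-Brownian motion with $G=\oF$.

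\begin{theorem}\label{thm:GBM}
For every $\omega\in\Omega_0$, the sets $\cK^\ep(0)$ converge to $\cK$ in the Hausdorff distance induced by $\rho$. In particular, all weak solutions converge to one Brownian motion if and only if $\uF=\oF$.
\end{theorem}

The proof is in Appendix~\ref{app:GBM}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Minimal solutions}\label{sec:extremal}
This subsection is deterministic. We fix $G\in\cE$, a domain $D$, $g\in C(\partial D)$ and $h\in L^\infty(D)$.

\begin{lemma}\label{lem:regular}
Let $B$ be a ball and $u\in C(\overline B)$. If $\Pm(D^2u)\le L$ and $\Pm(D^2u)\ge-L$ in $B$ for some $L\ge0$, then $u\in\Wl(B)$.
\end{lemma}

\begin{proof}
Let $\gamma(t):=\max\{-1,\min\{t,1\}\}$. For $v\in C(\overline B)$, let $z$ solve $\Pm(D^2z)=(L+1)\gamma(n(v-u))$ with $z=u$ on $\partial B$. By (V2)--(V4), the map $v\mapsto z$ is continuous with relatively compact range. By Schauder's theorem it has a fixed point $v_n$, and $(v_n)$ is bounded in $\Wl(B)$.

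Suppose that $\max(v_n-u)>1/n$. The maximum is attained in $B$, and near a maximum point we have $\Pm(D^2v_n)=L+1$ almost everywhere. Using $v_n$ as a test function contradicts $\Pm(D^2u)\le L$. In the same way, $v_n-u\ge-1/n$. Hence $v_n\to u$ uniformly, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:extremal}
For $k\ge\|G\|$, let $G_k:=\min\{G,\Pm+k\}$. Then $\cS(G_k,D,g,h)$ has exactly one element $u_k$, which lies in $\Wl(D)$ and satisfies $G(D^2u_k,x)\ge h$ almost everywhere. As $k\to\infty$, it converges uniformly to $\uU:=\uU(G,D,g,h)$. Moreover:
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $V\subset D$ is open, $v\in C(\overline V)$ and $G(D^2v,x)\le h$ in $V$, then
\begin{equation}\label{eq:comp}
\uU-v\le\max_{\partial V}\,(\uU-v)\quad\text{in }V.
\end{equation}
\item For any other data $g',h'$,
\begin{equation}\label{eq:lip}
\|\uU-\uU(G,D,g',h')\|_\infty\le\|g-g'\|_\infty+C\diam(D)\|h-h'\|_{L^d(D)}.
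\end{equation}
\item If $G$ also depends on $\omega$, jointly measurably and with $\|G\|$ uniformly bounded, then $\omega\mapsto\uU\in C(\oD)$ is measurable.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G_k\in\cE$, $G_k(0,\cdot)=G(0,\cdot)$ and $\Pm-\|G\|\le G_k\le\Pm+k$. A solution $u_k$ exists by (V3). It lies in $\Wl(D)$ by Lemma~\ref{lem:regular}, and so $G(D^2u_k,x)\ge G_k(D^2u_k,x)=h$ almost everywhere. By \eqref{eq:add} and (V2), it can be compared with every sub- and supersolution of $G_k=h$ on every open subset of $D$. This gives uniqueness, the monotonicity $u_k\le u_{k'}$ for $k\le k'$, and \eqref{eq:comp} and \eqref{eq:lip} for $u_k$ in place of $\uU$. By (V4) and (V5), $u_k$ converges uniformly to an element of $\cS(G,D,g,h)$. The limit inherits \eqref{eq:comp} and \eqref{eq:lip}, and by \eqref{eq:comp} it is the least element.

By (V4), (V5) and uniqueness, $u_k$ depends continuously on $G$, with respect to convergence in measure of $G(M,\cdot)$ on $D$ for all rational $M$. This topology is separable and metrizable, and $\omega\mapsto G$ is measurable for it by Fubini's theorem. This proves (c).
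\end{proof}

For $\psi\in C^2(\R^d)$ with $\psi\le g$ on $\partial D$, let $\cV_\psi$ be the set of supersolutions $v\in C(\oD)$ of $G=h$ with $v\ge\psi$ in $D$ and $v\ge g$ on $\partial D$. Put
\[
L:=1+\|G(D^2\psi,\cdot)-h\|_{L^\infty(D)},\qquad \beta_n(t):=L\min\{nt^+,1\}.
\]

\begin{lemma}\label{lem:penal}
For every $n\ge1$, there is a function $w_n$ with $w_n=\uU(G,D,g,h-\beta_n(\psi-w_n))$. It satisfies $\psi-1/n\le w_n\le v$ for all $v\in\cV_\psi$.
\end{lemma}

\begin{proof}
Existence follows from \eqref{eq:lip}, (V4) and Schauder's theorem. If $\psi-w_n$ had a maximum larger than $1/n$, it would be attained in $D$, and $G(D^2w_n,x)\le h-L$ would hold near the maximum point. Testing with $\psi$ contradicts the choice of $L$.

Let $v\in\cV_\psi$ and $V:=\{w_n>v\}$. In $V$ we have $w_n>\psi$, so the penalty vanishes there. Since $w_n\le v$ on $\partial V$, \eqref{eq:comp} shows that $V$ is empty.
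\end{proof}

\begin{lemma}\label{lem:between}
Let $v_-\le v_+$ in $C(\oD)$ be a subsolution and a supersolution of $G=h$, with $v_-\le g\le v_+$ on $\partial D$. Then there is $w\in\cS(G,D,g,h)$ with $v_-\le w\le v_+$.
\end{lemma}

\begin{proof}
First fix a smooth $\psi\le v_-$. By (V4), a subsequence of the functions $w_n$ from Lemma~\ref{lem:penal} converges uniformly. By (V5), its limit $w_\psi$ belongs to $\cV_\psi$ and is a solution in $\{w_\psi>\psi\}$. It equals $g$ on $\partial D$, and it is the least element of $\cV_\psi$. In particular, $w_\psi\le v_+$ and $\|w_\psi-w_{\psi'}\|_\infty\le\|\psi-\psi'\|_\infty$.

Now let $\psi\to v_-$ uniformly. Then $w_\psi$ converges uniformly to a supersolution $w$ with $v_-\le w\le v_+$ and boundary values $g$, which is a solution in $\{w>v_-\}$. If $w(x_0)=v_-(x_0)$ and $w-\varphi$ has a local maximum at $x_0$, then so does $v_--\varphi$. Hence $w$ is a subsolution at these points too.
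\end{proof}

\subsection{Contact sets and the effective operators}
For $M\in\Sd$ and $c\in\R$, let $G(N,x):=F(M+N,x,\omega)-c$. For a ball $V$, put $w_V:=\uU(G,V,0,0)$. For $R\in\mathbb N\cup\{\infty\}$, define
\[
\Gamma_R=\Gamma_R(M,c,\omega):=\{x\in\R^d\colon w_V(x)\le0\text{ for every ball }V\ni x\text{ of radius less than }R\}.
\]
It is enough to consider balls with rational center and radius. Indeed, if $w_V(x)>0$, there is a rational ball $V'\subset V$ containing $x$ with $w_V<w_V(x)$ on $\partial V'$, and then $w_{V'}(x)>0$ by \eqref{eq:comp}. By Lemma~\ref{lem:extremal}~(c), the indicator function of $\Gamma_R$ is therefore jointly measurable in $(x,\omega)$. It is stationary by construction. Set
\[
\theta_R(M,c):=\mathbb E\,\big|\Gamma_R\cap[0,1)^d\big|.
\]
Since $\Gamma_R\searrow\Gamma_\infty$, we have $\theta_R\searrow\theta_\infty$. By the ergodic theorem, see \cite[Section~7.1]{JKO}, there is an event $\Omega_F$ of probability one on which
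\begin{equation}\label{eq:ergodic}
\lim_{\ep\to0}|E\cap\ep\Gamma_R(M,c,\omega)|=\theta_R(M,c)\,|E|
\end{equation}
for all bounded Borel sets $E$, all $R$ and all rational $M,c$. We define
\[
\uF(M):=\inf\{c\colon\theta_\infty(M,c)>0\},\qquad \oF:=(\underline{F^*})^*,\qquad \Omega_0:=\Omega_F\cap\Omega_{F^*}.
\]

\begin{lemma}\label{lem:elliptic}
The function $\theta_\infty(M,\cdot)$ is non-decreasing, $\uF\in\cE$ and $|\uF(0)|\le K$.
\end{lemma}

\begin{proof}
If $c-c'\ge\Pp(M-M')$, every supersolution for the parameters $(M',c')$ is a supersolution for $(M,c)$. By \eqref{eq:comp}, $\Gamma_\infty(M',c',\omega)\subset\Gamma_\infty(M,c,\omega)$. This gives the monotonicity and $\uF(M)\le\uF(M')+\Pp(M-M')$. Exchanging $M$ and $M'$ gives the other ellipticity inequality.

Let $M=0$. If $c\ge K$, the zero function is a supersolution, and $\Gamma_\infty=\R^d$. If $c<-K$ and $V=B_r(y)$, a small positive multiple of $r^2-|x-y|^2$ is a classical subsolution. Then $w_V>0$ in $V$, and $\Gamma_\infty$ is empty.
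\end{proof}

\begin{proposition}\label{prop:quadratic}
Let $\omega\in\Omega_F$. For every ball $B$ and every quadratic polynomial $q$,
\[
\uU\big(F^\ep,B,q,\uF(D^2q)\big)\to q\quad\text{uniformly on }\overline B.
\]
\end{proposition}

\begin{proof}
We may assume that $q(x)=\frac12x\cdot Mx$. For $c\in\R$ and $G$ as above, set
\[
w^\ep:=\uU(F^\ep,B,q,c)-q=\uU(G^\ep,B,0,0)=\ep^2w_{B/\ep}(\cdot/\ep).
\]
By \eqref{eq:lip}, $w^\ep$ is Lipschitz continuous in $(M,c)$, uniformly in $\ep$. Since $\uF$ is continuous, it suffices to prove the following two statements for rational $M$ and $c$.

\smallskip
\emph{Step 1: If $c>\uF(M)$, then $\limsup_\ep\max w^\ep\le0$.} Here $\theta_\infty(M,c)>0$. By \eqref{eq:ergodic}, every ball meets $\ep\Gamma_\infty$ once $\ep$ is small. We have $w^\ep\le0$ on $B\cap\ep\Gamma_\infty$, and the functions $w^\ep$ are equicontinuous on $\overline B$ by (V4). The claim follows.

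\smallskip
\emph{Step 2: If $c<\uF(M)$, then $\liminf_\ep\min w^\ep\ge0$.} Here $\theta_\infty(M,c)=0$. Given $\delta>0$, choose a finite $R$ with $\theta_R(M,c)|B|<\delta$. By \eqref{eq:ergodic}, for small $\ep$ there is an open set $O\subset B$ with $|O|<\delta$ that contains $B\cap\ep\Gamma_R$ and all points of $B$ within distance $2\ep R$ of $\partial B$. Let $L:=1+\|G\|$, and let $z$ solve
\[
\Pp(D^2z)=-L\mathbf 1_O\ \text{ in }B,\qquad z=0\ \text{ on }\partial B.
\]
By \eqref{eq:add}, the function $v:=w^\ep+z$ satisfies $G^\ep(D^2v,x)\le-L\mathbf 1_O$.

We claim that $v\ge0$. Otherwise $v$ attains its minimum at some $x_0\in B$. Testing with a constant shows that $x_0\notin O$, because $G^\ep(0,\cdot)+L\ge1$. Hence every ball $V\ni x_0$ of radius less than $\ep R$ lies in $B$. In such a ball, $v-v(x_0)$ is a non-negative supersolution, so \eqref{eq:comp} gives $\uU(G^\ep,V,0,0)(x_0)\le0$. This means that $x_0\in B\cap\ep\Gamma_R\subset O$, a contradiction.

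By (V2), we conclude that $w^\ep\ge-z\ge-CL\diam(B)\delta^{1/d}$ for all small $\ep$.
\end{proof}

\subsection{Passing to the limit}

\begin{lemma}\label{lem:limit}
Let $\omega\in\Omega_F$ and $f\in C(\oD)$, and let $u^\ep\to u$ locally uniformly in $D$ along a sequence $\ep\to0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $F^\ep(D^2u^\ep,x)\le f$, then $\uF(D^2u)\le f$.
\item If $u^\ep=\uU(F^\ep,D,g,f)$, then also $\uF(D^2u)\ge f$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (V1) and continuity, it suffices to test with quadratic polynomials $q$ that touch $u$ strictly at a point $x_0$. Put $c:=\uF(D^2q)$. For a small ball $B$ centered at $x_0$, let $v^\ep:=\uU(F^\ep,B,q,c)$. Then $v^\ep\to q$ by Proposition~\ref{prop:quadratic}.

(a) Suppose that $q-u$ has a strict local maximum at $x_0$ and that $c>f(x_0)$. If $B$ is small, $u^\ep$ is a supersolution of $F^\ep=c$ in $B$. Applying \eqref{eq:comp} to $v^\ep$ and letting $\ep\to0$ gives $(q-u)(x_0)\le\max_{\partial B}(q-u)$, a contradiction.

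(b) Suppose that $u-q$ has a strict local maximum at $x_0$ and that $c<f(x_0)$. If $B$ is small, $v^\ep$ is a supersolution of $F^\ep=f$ in $B$. Applying \eqref{eq:comp} to $u^\ep$ gives $(u-q)(x_0)\le\max_{\partial B}(u-q)$ in the limit, again a contradiction.
\end{proof}

\subsection{Conclusion}
Fix $\omega\in\Omega_0$. By (V4), Lemma~\ref{lem:limit} and uniqueness for the effective equation, $\uu^\ep\to\uu$. Applying this to $F^*$ gives $\ou^\ep\to\ou$, which proves (a). For a quadratic polynomial $q$, the solutions $\oU(F^\ep,B_1,q,\oF(D^2q))$ converge to $q$. Lemma~\ref{lem:limit}~(a) then shows that $\uF(D^2q)\le\oF(D^2q)$.

We turn to (b). By (V4) and Lemma~\ref{lem:limit}~(a), applied to $F$ and $F^*$, every sequence $u^\ep\in\cS^\ep$ has a subsequence converging to an element of $\cS$. The set $\cS$ is relatively compact by (V4). It therefore remains to approximate each fixed $u\in\cS$ by elements of $\cS^\ep$.

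Let $\delta>0$, and choose a smooth $\psi$ with $u-\delta\le\psi\le u$. Apply Lemma~\ref{lem:penal} with $G=\uF$, $h=f$ and $n\ge1/\delta$. Since $u\in\cV_\psi$, we obtain a function $w$ with $u-2\delta\le w\le u$ and boundary values $g$ that solves $\uF(D^2w)=f_1$ for some $f_1\in C(\oD)$ with $f_1\le f$. By part (a),
\[
v_+^\ep:=\uU(F^\ep,D,g,f_1)\to w.
\]
Thus $v^\ep_+$ is a supersolution of $F^\ep=f$, and $\|v^\ep_+-u\|_\infty\le3\delta$ for small $\ep$. The same argument for $F^*$ and $-u$ gives a subsolution $v^\ep_-$ with $\|v^\ep_--u\|_\infty\le3\delta$. By Lemma~\ref{lem:between}, there is $u^\ep\in\cS^\ep$ between $v^\ep_--3\delta$ and $v^\ep_++3\delta$. It satisfies $\|u^\ep-u\|_\infty\le6\delta$, and Theorem~\ref{thm:main} is proved.\qed

\appendix

\section{Proof of Theorem~\ref{thm:criterion}}\label{app:criterion}

The implication (ii)$\Rightarrow$(i) is Proposition~\ref{prop:equal}, applied to $F-\sigma$. Suppose that (ii) fails. After subtracting a continuous periodic function from $F$, we may assume that $F=0$ has distinct extremal solutions $\uu\le\ou$ with the same boundary values in some domain $D$. We construct a periodic solution that can be modified inside one ball, and turn this freedom into a strict supersolution.

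\smallskip
\emph{Step 1: Reduction to a small ball.} For small $\kappa>0$, the function $\ou-\uu+\kappa|x|^2$ attains its maximum at some $y\in D$. The function $v:=\uu-\kappa|x|^2+\kappa|x-y|^2$ differs from $\uu$ by an affine function, so it is a solution, and $\ou-v$ has a strict maximum at $y$. Let $B:=B_r(y)\subset D$ with $r\le1/4$. By \eqref{eq:comp}, $\ou$ is not the minimal solution in $B$ for its own boundary values. Hence uniqueness fails in $B$. By \eqref{eq:lip}, there are a smooth periodic function $\phi$ and $\delta>0$ such that it fails for all boundary values within $\delta$ of $\phi$.

\smallskip
\emph{Step 2: A periodic solution.} Let $\zeta\ge0$ be smooth and periodic with zero set $\overline B+\Z^d$. Choose $L$ with $2\lambda dL\ge\sup_{x,x'}|F(D^2\phi(x),x')|$. Let $b\ge\delta/2$ be a smooth periodic function that equals $\delta+L(r^2-|x-y|^2)$ near $\overline B$. Let $F_\eta$ be the mollification of $F$ in $x$, and consider
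\[
F_\eta(D^2\chi,x)=(n\zeta+\eta)(\chi-\phi)\quad\text{in }\R^d.
\]
The functions $\phi+b$ and $\phi-b$ are a classical supersolution and subsolution. Near $\overline B+\Z^d$ this follows from the choice of $L$. Elsewhere $\zeta$ is bounded away from zero, so it holds for a large $n$ independent of $\eta$.

This equation is uniformly elliptic, Lipschitz in $x$ and strictly monotone in $\chi$. By comparison and Perron's method \cite{IL}, it has a continuous periodic solution with $|\chi-\phi|\le b$. Letting $\eta\to0$ and using (V1), (V4) and (V5), we obtain a periodic solution $\chi$ of
\[
F(D^2\chi,x)=\sigma,\qquad \sigma:=n\zeta(\chi-\phi).
\]
The function $\sigma$ is continuous and periodic and vanishes in $B$, and $|\chi-\phi|\le\delta$ on $\partial B$. Put $G:=F-\sigma$. Since $\ep^2\chi(\cdot/\ep)\to0$, Lemma~\ref{lem:limit}~(a) and its reflection give $\underline G(0)\le0\le\overline G(0)$.

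\smallskip
\emph{Step 3: A strict supersolution.} By Step~1, there is a solution $u\ne\chi$ of $G=0$ in $B$ with $u=\chi$ on $\partial B$. Passing to $G^*$ if necessary, we may assume that $u(x_0)<\chi(x_0)$ for some $x_0\in B$. For small $\kappa>0$, the function $\tilde u:=u+\kappa(1-|x-y|^2)$ is smaller than $\chi$ in a ball $B_s(x_0)\subset B$ and larger than $\chi$ near $\partial B$. Replace $\chi$ by $\min\{\chi,\tilde u\}$ in $B$, and periodically in its translates. The result $\tilde\chi$ satisfies
\[
G(D^2\tilde\chi,x)\le0\ \text{ in }\R^d,\qquad G(D^2\tilde\chi,x)\le-2\lambda d\kappa\ \text{ in }B_s(x_0)+\Z^d.
\]
Let $\Phi(x):=\sum_{z\in\Z^d}e^{-\beta|x-x_0-z|^2}$ with $\beta>2d\Lambda/(\lambda s^2)$. We have
\[
\Pm\big(D^2e^{-\beta|x|^2}\big)\ge\big(4\lambda\beta^2|x|^2-2d\Lambda\beta\big)e^{-\beta|x|^2}>0\qquad\text{for }|x|\ge s/2.
\]
Since $\Pm$ is superadditive and $\Phi$ is smooth and periodic, $\Pm(D^2\Phi)$ has a positive lower bound outside $B_{s/2}(x_0)+\Z^d$. By \eqref{eq:add}, for small $t>0$ there is $c>0$ with $G(D^2(\tilde\chi-t\Phi),x)\le-c$ in $\R^d$. Rescaling this bounded function and using Lemma~\ref{lem:limit}~(a), we get $\underline G(0)\le-c<0\le\overline G(0)$.\qed

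\section{Proof of Theorem~\ref{thm:GBM}}\label{app:GBM}

We use the following standard facts \cite[Chapter~2]{K80}, \cite[Chapters~6 and~12]{SV}. The sets $\cK^\ep(x)$ are non-empty, convex and compact, and they have a closed graph in $x$. They are stable under continuation from a fixed time with a measurable kernel of solutions. It\^o's formula holds for $W^{2,d}$-functions. For starting points in a bounded set, all the laws under consideration are tight, and $\sup_{s\le t}|X_s|$ has uniformly bounded moments.

Let $\tau_R$ be the exit time from $B_R$. We apply \cite[Theorem~3.3]{CPP} with a one-point control set and no drift. For $p<d$ close to $d$, it states that $x\mapsto\inf_{P\in\cK^\ep(x)}E^P[g(X_{\tau_R})-c\tau_R]$ is the least supersolution of $F^\ep=c$ in $B_R$ with boundary values at least $g$, where Definition~\ref{def:visc} is used with test functions in $W^{2,p}_{\mathrm{loc}}$. For such $p$, (V1) and (V5) remain valid \cite{CCKS}. Hence the limit $\uU$ in Lemma~\ref{lem:extremal} is a supersolution in this sense too, and
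\begin{equation}\label{eq:rep}
\inf_{P\in\cK^\ep(x)}E^P\big[g(X_{\tau_R})-c\tau_R\big]\le\uU(F^\ep,B_R,g,c)(x).
\end{equation}

Fix $\omega\in\Omega_0$ and arbitrary sequences $\ep_n\to0$ and $x_n\to x$. For $M\in\Sd$, put $q(y):=\frac12y\cdot My$ and $Z_t:=q(X_t)-\uF(M)t$.

\smallskip
\emph{Step 1: Limit points.} Fix $R>\sup_n|x_n|$. By Proposition~\ref{prop:quadratic} and Lemma~\ref{lem:extremal}, applied in $B_{R+1}$, there are $v_n\in W^{2,d}(B_R)$ with $v_n\to q$ uniformly and $F^{\ep_n}(D^2v_n,\cdot)\ge\uF(M)$ almost everywhere. By It\^o's formula,
\begin{equation}\label{eq:submart}
v_n(X_{t\wedge\tau_R})-\uF(M)(t\wedge\tau_R)\ \text{ is a submartingale under every law in }\cK^{\ep_n}(x_n).
\end{equation}
Let $P$ be a limit point of a sequence $P_n\in\cK^{\ep_n}(x_n)$. By the moment bounds, $X$ is a $P$-martingale, and the error caused by stopping at $\tau_R$ on a bounded time interval tends to zero as $R\to\infty$, uniformly in $n$. Hence $Z$ is a $P$-submartingale. This means that $\frac12\tr(M\,d\langle X\rangle_t)\ge\uF(M)\,dt$. Since this holds for all rational $M$, the covariation has a density with values in $2\cA$. In particular, $P\in\cK$ if $x=0$.

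\smallskip
\emph{Step 2: Exposed points.} Let $W^A_y$ be the law of the Brownian motion with covariance $2A$ started at $y$. Let $\cA'$ be the set of $A\in\cA$ such that $\rho(W^A_y,\cK^\ep(y))\to0$ as $\ep\to0$, locally uniformly in $y$. We claim that $\cA'$ contains every exposed point $A$ of $\cA$.

Choose $M$ such that $A$ is the only minimizer of $\tr(\,\cdot\,M)$ on $\cA$. For fixed $R$, \eqref{eq:rep} and Proposition~\ref{prop:quadratic} provide $P_n\in\cK^{\ep_n}(x_n)$ with $E^{P_n}[Z_{\tau_R}]\le q(x)+o(1)$. By \eqref{eq:submart} and optional stopping,
\[
\sup_{t\ge0}E^{P_n}[Z_{t\wedge\tau_R}]\le q(x)+o(1).
\]
By a diagonal argument, we may arrange this with radii $R=R_n\to\infty$. Then every limit point $P$ of $(P_n)$ satisfies $E^P[Z_t]\le q(x)=Z_0$. By Step~1, $Z$ is a $P$-martingale. So the density of $\frac12\langle X\rangle$ minimizes $\tr(\,\cdot\,M)$ on $\cA$ and must equal $A$. L\'evy's theorem gives $P=W^A_x$. Since the sequences $(\ep_n)$ and $(x_n)$ were arbitrary, $A\in\cA'$.

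\smallskip
\emph{Step 3: Continuation.} Let $\cL$ be the closed set of laws $P$ with $\rho(P,\cK^{\ep_n}(x_n))\to0$. Take $P\in\cL$, $t\ge0$, $A_1,\dots,A_m\in\cA'$ and non-negative weights $\pi_1,\dots,\pi_m$ with sum one that are measurable functions of the path up to time $t$. Let $P'$ agree with $P$ up to time $t$ and then continue according to $\sum_i\pi_iW^{A_i}_{X_t}$. We claim that $P'\in\cL$.

Suppose first that the weights are continuous. Choose $P_n\in\cK^{\ep_n}(x_n)$ with $P_n\to P$, and Borel kernels $y\mapsto Q^n_{i,y}\in\cK^{\ep_n}(y)$ that minimize the distance to $W^{A_i}_y$. Continuing $P_n$ at time $t$ according to $\sum_i\pi_iQ^n_{i,X_t}$ gives an element of $\cK^{\ep_n}(x_n)$. These elements converge to $P'$, because $Q^n_{i,y}\to W^{A_i}_y$ locally uniformly in $y$. General weights are $L^1(P)$-limits of continuous ones, and the corresponding laws converge in total variation. This proves the claim.

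With deterministic weights, we can switch between finitely many matrices of $\cA'$ at any finite set of times. Switching faster and faster shows that $W^A_x\in\cL$ for every convex combination $A$ of these matrices. Hence $\cA'$ is convex, and it is clearly closed. By Straszewicz's theorem, $\cA$ is the closed convex hull of its exposed points, so $\cA'=\cA$.

\smallskip
\emph{Step 4: Approximation.} Let $x_n=0$ and $P\in\cK$. Under $P$ we have $X=\int\sqrt{2\alpha_s}\,dB_s$ for a Brownian motion $B$ and a predictable $\cA$-valued process $\alpha$. Approximate $\alpha$, locally in $L^2$, by adapted $\cA$-valued step processes $\alpha'$ with finitely many values and finitely many deterministic jump times $t_j$. The processes $X':=\int\sqrt{2\alpha'_s}\,dB_s$ converge to $X$. The law of $X'$ arises from finitely many applications of Step~3, the weights at time $t_j$ being the conditional distribution of the next value of $\alpha'$ given the past of $X'$. Hence $P\in\cL$.

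Since $\cK$ is tight, it is totally bounded, and this approximation is uniform over $P\in\cK$. Together with Step~1, this proves the Hausdorff convergence. Finally, $\cK$ is a singleton exactly when $\cA$ is, that is, when $\uF=\oF$.\qed

{\small
\begin{thebibliography}{99}
\bibitem{AS1} S.~N. Armstrong and C.~K. Smart, \emph{Stochastic homogenization of fully nonlinear uniformly elliptic equations revisited}, Calc. Var. Partial Differential Equations 50 (2014), 967--980.
\bibitem{AS2} S.~N. Armstrong and C.~K. Smart, \emph{Quantitative stochastic homogenization of elliptic equations in nondivergence form}, Arch. Ration. Mech. Anal. 214 (2014), 867--911. Corrected version: arXiv:1306.5340.
\bibitem{AS3} S.~N. Armstrong and C.~K. Smart, \emph{Regularity and stochastic homogenization of fully nonlinear equations without uniform ellipticity}, Ann. Probab. 42 (2014), 2558--2594.
\bibitem{CC} L.~A. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.
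\bibitem{CCKS} L. Caffarelli, M.~G. Crandall, M. Kocan and A. \'Swi\k{e}ch, \emph{On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. 49 (1996), 365--397.
\bibitem{CS} L.~A. Caffarelli and P.~E. Souganidis, \emph{Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media}, Invent. Math. 180 (2010), 301--360.
\bibitem{CSW} L.~A. Caffarelli, P.~E. Souganidis and L. Wang, \emph{Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media}, Comm. Pure Appl. Math. 58 (2005), 319--361.
\bibitem{CKLS} M.~G. Crandall, M. Kocan, P.-L. Lions and A. \'Swi\k{e}ch, \emph{Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations}, Electron. J. Differential Equations 1999, No.~24.
\bibitem{CPP} D. Criens, H. Park and J. Park, \emph{Stochastic control representations for extremal solutions of HJB Dirichlet problems with measurable coefficients}, arXiv preprint, November 2026.
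\bibitem{DNS} Y. Dolinsky, M. Nutz and H.~M. Soner, \emph{Weak approximation of $G$-expectations}, Stochastic Process. Appl. 122 (2012), 664--675.
\bibitem{E} L.~C. Evans, \emph{Periodic homogenisation of certain fully nonlinear partial differential equations}, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 245--265.
\bibitem{HM} J. Huang and Y. Ma, \emph{Quantitative homogenization and large-scale regularity for nondivergence-form equations under a critical ellipticity moment}, arXiv:2609.38849, 2026.
\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.
\bibitem{JS} R. Jensen and A. \'Swi\k{e}ch, \emph{Uniqueness and existence of maximal and minimal solutions of fully nonlinear elliptic PDE}, Commun. Pure Appl. Anal. 4 (2005), 199--207.
\bibitem{JKO} V.~V. Jikov, S.~M. Kozlov and O.~A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
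\bibitem{Ko} S. Koike, \emph{Perron's method for $L^p$-viscosity solutions}, Saitama Math. J. 23 (2005), 9--28.
\bibitem{K80} N.~V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.
\bibitem{K85} N.~V. Krylov, \emph{$G$-convergence of elliptic operators in nondivergence form}, Math. Notes 37 (1985), 290--292.
\bibitem{K12} N.~V. Krylov, \emph{On the existence of smooth solutions for fully nonlinear elliptic equations with measurable ``coefficients'' without convexity assumptions}, Methods Appl. Anal. 19 (2012), 119--146.
\bibitem{K18} N.~V. Krylov, \emph{Sobolev and Viscosity Solutions for Fully Nonlinear Elliptic and Parabolic Equations}, Amer. Math. Soc., 2018.
\bibitem{MPS} A. Maugeri, D.~K. Palagachev and L.~G. Softova, \emph{Elliptic and Parabolic Equations with Discontinuous Coefficients}, Wiley-VCH, 2000.
\bibitem{N} N. Nadirashvili, \emph{Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 24 (1997), 537--549.
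\bibitem{PV} G.~C. Papanicolaou and S.~R.~S. Varadhan, \emph{Diffusions with random coefficients}, in: Statistics and Probability: Essays in Honor of C.~R. Rao, North-Holland, 1982, 547--552.
\bibitem{P} S. Peng, \emph{Nonlinear Expectations and Stochastic Calculus under Uncertainty}, Springer, 2019.
\bibitem{Saf} M.~V. Safonov, \emph{Nonuniqueness for second-order elliptic equations with measurable coefficients}, SIAM J. Math. Anal. 30 (1999), 879--895.
\bibitem{Spr} T. Sprekeler, \emph{Homogenization of nondivergence-form elliptic equations with discontinuous coefficients and finite element approximation of the homogenized problem}, SIAM J. Numer. Anal. 62 (2024), 646--666.
\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.
\bibitem{Y} V.~V. Yurinski\u{\i}, \emph{Averaging of second-order nondivergent equations with random coefficients}, Sibirsk. Mat. Zh. 23 (1982), 176--188.
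\bibitem{ZS} V.~V. Zhikov and M.~M. Sirazhudinov, \emph{On $G$-compactness of a class of nondivergence elliptic operators of second order}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 718--733.
\end{thebibliography}}

\end{document}
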